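\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Singular sets of $C^{1,1}$ solutions]{Singular sets of $C^{1,1}$ solutions to elliptic equations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\textbf{Introduction}}

The purpose of this note is to show that in $\R^3$ a bound on the Hessian does not make a solution of a smooth elliptic equation classical, and does not even make its singularities isolated. We study
\begin{equation}
F(D^2u)=0, \label{FN}
\end{equation}
where $F$ is uniformly elliptic, that is, $\lambda I\le DF\le\lambda^{-1}I$ for some $\lambda>0$. Viscosity solutions are $C^{2,\alpha}$ in the plane, by Nirenberg \cite{Ni}, and for convex $F$, by Evans and Krylov (see \cite{CC}). Nonclassical solutions were found in dimension twelve by Nadirashvili and Vl\u{a}du\c{t} \cite{NV1}, in dimension five by these authors and Tkachev \cite{NTV}, and recently in dimension four by Kim \cite{K}.

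Dimension three was left open, and there the homogeneous solutions point toward regularity. Han, Nadirashvili and Yuan \cite{HNY} proved that homogeneous order one $W^{2,2}_{loc}$ solutions of linear uniformly elliptic equations $a_{ij}D_{ij}v=0$ in $\R^3$ are linear. They deduced that homogeneous order two solutions of (\ref{FN}), smooth off the origin, are quadratic. Other orders were excluded in \cite{NY} for $F\in C^1$. If blow-ups were homogeneous, as they are for minimal surfaces, then $C^{1,1}$ solutions in $\R^3$ would be smooth, and the planar theory alone would confine singularities to a set of dimension zero. Both conclusions are false.

\begin{theorem}
\label{main} There exist a $C^\infty$ uniformly elliptic $F$, a viscosity solution $u$ of (\ref{FN}) in $\R^3$ with $D^2u\in L^\infty(\R^3)$, and a closed set $\Sigma$ of positive Hausdorff dimension, such that $u$ is smooth outside $\Sigma$ and is twice differentiable at no point of $\Sigma$. Moreover, $F(M)=\tr M$ outside a compact set of matrices, and for some $\rho\in(0,1)$
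\begin{equation}
u(\rho x)=\rho^2u(x)\quad\text{for all }x\in\R^3. \label{DH}
\end{equation}
\end{theorem}

Thus the plane is the last dimension in which all solutions, or all $C^{1,1}$ solutions, are classical. Armstrong, Silvestre and Smart \cite{ASS} proved that when $DF$ is uniformly continuous, the singular set in $\R^n$ has dimension at most $n-\epsilon$, with $\epsilon=\epsilon(n,\lambda)>0$. Adding dummy variables in Theorem \ref{main} shows that this bound cannot be replaced by $n-3$ for any $n\geq3$. Chu \cite{Ch} constructed large singular sets in dimensions $n\ge5$ for operators which are only required to be Lipschitz. The dimension of our $\Sigma$ is small, and we do not know whether it can approach three. Our $F$ is not claimed to be a function of the eigenvalues.

On the way to Theorem \ref{main} we obtain a simpler example.

\begin{theorem}
\label{point} There are $F$, $u$ and $\rho$ as in Theorem \ref{main}, but with $\Sigma=\{0\}$.
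\end{theorem}

The first derivatives $v$ of this solution are Lipschitz, lie in $W^{2,2}_{loc}(\R^3)$, solve the linearized equation, and satisfy $v(\rho x)=\rho v(x)$. They are not all linear. So both rigidity statements of \cite{HNY} fail when homogeneity is required for only one dilation.

Huang \cite{Hu} showed that $C^{1,1}$ solutions of a smooth equation are classical provided that its entire solutions with bounded Hessian are quadratic. This Liouville property can fail in $\R^3$ even among smooth solutions. For a linear counterpart, see Caneti \cite{Ca}.

\begin{theorem}
\label{entire} For some $C^\infty$ uniformly elliptic $F$, equation (\ref{FN}) has a solution in $C^\infty(\R^3)$ which has bounded Hessian and is not a quadratic polynomial.
\end{theorem}

The construction rests on a picture in the plane. Write $x=(w,z)\in\C\times\R$. Every embedded curve $q(z)$ in $\C$ gives a function $\operatorname{Re}(\overline{q(z)}w^2)$ whose Hessians have indefinite differences, as they must for a solution of (\ref{FN}). The curve may be deformed slowly as $\log|w|$ decreases, but this alone uses up too many scales to keep the Hessian oscillating. Now the partial Legendre transform in $w$ inverts the curve in the unit circle. One fixed cutoff moves a piece of the curve as close to $0$ as we wish, and the inverted piece is then a huge circle traversed at a huge speed. This recovers all the lost scales. We let the Hessian travel forever around three such circles, which are almost tangent to one another. This proves Theorem \ref{point}, see Section 3. In Section 4 we fold the curve so that two parallel strands enter each circle, as in Smale's horseshoe. Each step then produces two copies of the configuration, and $\Sigma$ is locally a Cantor set.

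The method of prescribing $u$ first and fitting $F$ to its Hessians is due to \cite{NV1}, and our Lemma \ref{ext} is a variant of the extension arguments in \cite{NV1,Ch,K}. Legendre transforms and rotations of nearly degenerate solutions were used in \cite{NV2,WY,MS} to create singularities for the special Lagrangian equation, where uniform ellipticity is lost. Localized perturbations of a cubic appear in \cite{Ch}. The $C^{1,1}$ example of \cite{K}, which is built on the Hopf map, also varies slowly and periodically in $\log|x|$.

\section{\textbf{Spacelike Sets of Hessians}}

A symmetric matrix is \emph{indefinite} if it has both a positive and a negative eigenvalue, and \emph{semidefinite} otherwise. We use the operator norm. The function $m(M)=\min\{\lambda_{\max}(M),-\lambda_{\min}(M)\}$ is $1$-Lipschitz, and it is positive exactly on the indefinite matrices.

We call a smooth matrix valued map $H$ \emph{spacelike} on a set $E$ if $H(x)-H(y)$ and $\partial_eH(x)$ are indefinite for all $x\ne y$ in $E$ and all directions $e\ne0$. A function $f$ is \emph{admissible} on $E$ if $D^2f$ is spacelike on $E$. If $E$ is compact, this gives
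\[
m(D^2f(x)-D^2f(y))\ge c_0|x-y|,\qquad m(\partial_eD^2f(x))\ge c_0|e|
\]
for some $c_0>0$. Hence on a closed ball, or on the product of a closed annulus and a closed interval, admissibility is an open condition in $C^3$.

\begin{lemma}
\label{ext} Let $\Gamma$ be a compact set of symmetric matrices, any two of which have indefinite difference. Suppose that near each $M\in\Gamma$, the set $\Gamma$ lies in a smooth submanifold whose nonzero tangent vectors at $M$ are indefinite. Then there is a smooth uniformly elliptic $F$ which vanishes on $\Gamma$ and equals the trace outside a compact set.
\end{lemma}

\begin{proof}
Separating the tangent space at $M$ from $\{N\ge0:\tr N=1\}$, we find a positive definite matrix normal to it. This matrix is the gradient at $M$ of a smooth function vanishing on the submanifold. A partition of unity now gives a smooth $G$ near $\Gamma$ with $G=0$ and $DG>0$ on $\Gamma$. Fix $d>0$ such that $DG>0$ in the closed $2d$-neighborhood of $\Gamma$, and let
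\[
\mathcal{P}(N)=\max\{\tr(AN):\lambda I\le A\le\lambda^{-1}I\}.
\]
If $\lambda$ is small and $\mathcal{N}$ is a small compact neighborhood of $\Gamma$, then
\[
G(M)-G(M')\le\mathcal{P}(M-M')\quad\text{for }M,M'\in\mathcal{N}.
\]
For $\|M-M'\|\le d$ this is the mean value theorem. The differences of elements of $\Gamma$ with norm at least $d$ form a compact set of indefinite matrices. On it $\mathcal{P}\ge1$ for small $\lambda$, and the remaining case follows by continuity.

Therefore $F_0(M)=\min_{M'\in\mathcal{N}}\{G(M')+\mathcal{P}(M-M')\}$ equals $G$ on $\mathcal{N}$. Since $\mathcal P$ is subadditive, $\lambda I\le DF_0\le\lambda^{-1}I$ almost everywhere. Take a cutoff $\phi$ supported in $\Int\mathcal{N}$ and equal to $1$ near $\Gamma$, and a fine mollification $\tilde F_0$ of $F_0$. Then $F_1=\phi F_0+(1-\phi)\tilde F_0$ is smooth, and it is uniformly elliptic because $(F_0-\tilde F_0)D\phi$ is small. Finally set $F=\phi_1F_1+(1-\phi_1)\tr$, where $\phi_1$ is a compactly supported logarithmic cutoff, equal to $1$ on $\Gamma$, with $(1+\|M\|)|D\phi_1(M)|$ uniformly small. Since $|F_1(M)-\tr M|\le C(1+\|M\|)$, this $F$ is uniformly elliptic.
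\end{proof}

We write $x=(w,z)$ with $w=x_1+ix_2\in\C=\R^2$ and $z=x_3$, and we put $Q_r=[-r,r]^3$. A symmetric $3\times3$ matrix is written as
\[
M=\begin{pmatrix} b&\xi\\ \xi^T&c\end{pmatrix},
\]
and the $2\times2$ matrix $b$ is called its \emph{block}. A matrix with indefinite block is indefinite. If $M$ is semidefinite, then
\begin{equation}
\|b\|\le|\tr b|,\qquad|\xi|^2\le|\tr b|\,|c|. \label{semi}
\end{equation}
For a complex number $q$, or a complex function $q(z)$, let
\[
[q]=\begin{pmatrix}\operatorname{Re}q&\operatorname{Im}q\\ \operatorname{Im}q&-\operatorname{Re}q\end{pmatrix},\qquad
P_q(w,z)=\tfrac12w^T[q(z)]w=\tfrac12\operatorname{Re}\big(\overline{q(z)}w^2\big).
\]
The eigenvalues of $[q]$ are $\pm|q|$, and $[q]^{-1}=[1/\bar q]$. The Hessian of $P_q$ has $b=[q]$, $\xi=[q']w$ and $c=P_{q''}$. Two special cases are
\[
P_1=\tfrac12(x_1^2-x_2^2),\qquad h:=P_{iz}=x_1x_2x_3.
\]

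\begin{lemma}
\label{model} (1) If $q$ is injective and $q'\ne0$, then $P_q$ is admissible.

(2) If $q'\ne0$, then at $t=0$ the derivative of $(x,t)\mapsto D^2P_{q-itq'}(x)$ in any nonzero direction is indefinite.

(3) If $f$ is close enough to $h$ in $C^3(Q_{60})$, then $(x,t)\mapsto D^2(f+tP_1)(x)$ is spacelike on $Q_{60}\times\R$.
\end{lemma}

\begin{proof}
By (\ref{semi}), a semidefinite matrix with traceless block has $b=0$ and $\xi=0$. For a difference of two Hessians of $P_q$, this says first that the two values of $z$ agree, and then that the two values of $w$ agree. For the derivative in a direction $(\dot w,\dot z,\dot t)$, it gives first $(\dot z-i\dot t)q'=0$ and then $[q']\dot w=0$. This proves (1) and (2). For $f=h$, the map in (3) is linear and injective and has traceless values. Replacing $h$ by $f$ adds a map with small Lipschitz constant.
\end{proof}

On the set $\mathcal{O}$ of matrices with indefinite block we have the involution
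\[
\mathcal{L}(M)=\begin{pmatrix} b^{-1}&-b^{-1}\xi\\ -\xi^Tb^{-1}&\xi^Tb^{-1}\xi-c\end{pmatrix}.
\]

\begin{lemma}
\label{leg} (1) For $M,M'\in\mathcal{O}$, the difference $M-M'$ is indefinite if and only if $\mathcal{L}(M)-\mathcal{L}(M')$ is. The differential of $\mathcal{L}$ also preserves indefiniteness.

(2) Let $W$ be smooth on $\R^3$, or on a slab $\{|z|<z_0\}$, with $D^2W\in\mathcal{O}$. Suppose that each $W(\cdot,z)$ is a quadratic form for large $|w|$. Then $\Phi=(D_wW,z)$ is a diffeomorphism of the domain. The partial Legendre transform $W^*$, defined by $W^*\circ\Phi=w\cdot D_wW-W$, satisfies $D^2W^*\circ\Phi=\mathcal{L}(D^2W)$.
\end{lemma}

\begin{proof}
Differentiation gives
\[
d\mathcal{L}_M(N)=-E^TNE,\qquad E=\begin{pmatrix} b^{-1}&-b^{-1}\xi\\0&1\end{pmatrix}.
\]
If $M\le M'$, then every matrix between them lies in $\mathcal{O}$. Integrating along the segment, we get $\mathcal{L}(M)\ge\mathcal{L}(M')$. Since $\mathcal L$ is an involution, (1) follows. In (2), each $D_wW(\cdot,z)$ is a proper local diffeomorphism of $\R^2$, hence a diffeomorphism. The formula for the Hessian follows by differentiating $DW^*\circ\Phi=(w,-W_z)$.
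\end{proof}

In particular, $W^*$ is admissible if $W$ is. Note also that $P_q^*=P_{1/\bar q}$.

\section{\textbf{The Case of One Singular Point}}

We first fix a cutoff of $P_1$. Let $g\in C_c^\infty(-3,3)$ satisfy $0\le g\le1$, $g''\le1$, and $g(t)=t^2/2$ on $[-1,1]$. For instance, take a regularized minimum of $t^2/2$ and a mollification of $(5/2-|t|)_+^2/2$. Let $\chi\in C_c^\infty(-7,7)$ satisfy $0\le\chi\le1$, $|\chi''|\le1/2$, and $\chi=1$ on $[-3,3]$. Set
\[
\psi(x)=\big(g(x_1)\chi(x_2)-\chi(x_1)g(x_2)\big)\chi(x_3),\qquad k=2+\max\|D^2\psi\|.
\]
Then $\psi=P_1$ on $Q_1$, $\psi$ is supported in $\Int Q_7$, and
\begin{equation}
\psi_{11}\le1,\qquad\psi_{22}\ge-1,\qquad|\psi_{jj}|\le\tfrac12\ \text{ if }|x_j|\ge3\quad(j=1,2). \label{psi}
\end{equation}
The first two inequalities also hold for $\psi^r(x)=r^2\psi(x/r)$.

Next we fix a deformation of curves. The second strand in (c) below is included for use in Section 4.

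\begin{lemma}
\label{curves} There are $L\ge300$ and a smooth family $q_s:\R\to\C$, $0\le s\le1$, such that

(a) $q_s'\ne0$, and $q_s(z)=-1/(1+iz)$ if $s=1$ or $|z|\ge L$;

(b) for $s>0$, $q_s$ is injective and omits $0$;

(c) for small $s\ge0$ and $|z|\le60$, $q_s(z)=s+iz$ and $q_s(-200-z)=ks+iz$;

(d) for $|z|\le60$, $q_0$ takes the value $iz$ only at $z$ and $-200-z$.
\end{lemma}

\begin{proof}
The curve $q_1$ runs clockwise around the circle with diameter $[-1,0]$, from $0$ to $0$. Let $\Pi=[0,k/2]\times[-61,61]\subset\C$. As $s$ decreases to $1/2$, push a finger out of the top of the circle. Lead it upward in the left half plane, then to the right above $\Pi$, and then down through $\Pi$. We do this through embedded curves, fixed near $0$, so that the last curve meets $\Pi$ exactly in the two vertical segments with real parts $1/2$ and $k/2$.

Being clockwise, this curve first runs down the right segment and then up the left one. Increasing diffeomorphisms of $\R$ equal to the identity outside a compact set form a convex set. So we may reparametrize in the course of the isotopy and arrange that
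\[
q_{1/2}(z)=\tfrac12+iz,\qquad q_{1/2}(-200-z)=\tfrac k2+iz\qquad\text{for }|z|\le61.
\]
We also make the isotopy stationary near $s=1/2$. For $s<1/2$, multiply the real parts on these two segments by $1-\beta(s)\chi_0(z)$ and leave the rest of the curve unchanged. Here $\chi_0\in C_c^\infty(-61,61)$ takes values in $[0,1]$ and equals $1$ on $[-60,60]$. The function $\beta$ vanishes near $1/2$, equals $1-2s$ near $0$, and satisfies $0\le\beta<1$ for $s>0$. The modified arcs stay in $\Pi$, and (a)--(d) follow.
\end{proof}

We shall choose small positive numbers $\eps$, $\delta$, $\mu$ in this order, each small in terms of the previous ones. Fix a smooth $\sigma:\R\to[0,1]$ with $\sigma=0$ on $(-\infty,1]$ and $\sigma=1$ on $[2,\infty)$. Define
\begin{gather*}
s(w)=\eps+(1-\eps)\sigma(\delta\log|w|),\\
W^0(w,z)=P_{q_{s(w)}}(w,z),\qquad W=W^0-(\eps-\mu)\psi.
\end{gather*}
Thus $W^0=P_{q_\eps}$ for $|w|\le e^{1/\delta}$, and $W=W^0=P_{q_1}$ outside the cylinder
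\[
Z=\{|w|\le e^{2/\delta},\ |z|\le L\}.
\]
Let $J(w,z)=(-w,-200-z)$. This is a point reflection, so $D^2(f\circ J)=(D^2f)\circ J$. On $Q_{60}$ we have
\begin{equation}
W=h+\eps P_1-(\eps-\mu)\psi,\qquad W\circ J=h+k\eps P_1, \label{sheets}
\end{equation}
and by (\ref{psi})
\begin{equation}
\mu\le W_{11}<k\eps,\qquad-k\eps<W_{22}\le-\mu. \label{wedge}
\end{equation}

\begin{lemma}
\label{adm} (1) Let $x\in Q_{56}$ and $|y_3|\le L+1$. If $D^2h(x)-D^2W^0(y)$ is within $\sqrt\eps$ of a semidefinite matrix, then $|y-x|<1$ or $|Jy-x|<1$.

(2) The functions $W^0$ and $W$ are admissible on $\R^3$, with Hessians in $\mathcal{O}$.
\end{lemma}

\begin{proof}
For fixed $\theta\in(0,1)$ we have, uniformly in $\ell>0$ and $\eps$,
\begin{equation}
\ell^{-2}W^0(\ell w,z)=P_{q_{s(\ell)}}+O(\delta)\quad\text{in }C^3(\{\theta\le|w|\le1\}). \label{slow}
\end{equation}
In particular, the block of $D^2W^0$ is $[q_{s(w)}(z)]+O(\delta)$. Also, for $|z|\le L+1$ the entries of $D^2W^0$ satisfy
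\begin{equation}
|\tr b|\le C_1\delta,\qquad C_1^{-1}|w|\le|\xi|\le C_1|w|,\qquad|c|\le C_1|w|^2, \label{size}
\end{equation}
where $C_1\geq1$ depends only on $\sigma$ and the family $q_s$.

(1) Write $y=(w,z)$. If $|w|\ge200C_1$, the semidefinite matrix has $|\tr b|\le C\sqrt\eps$, $|\xi|\ge|w|/(2C_1)$ and $|c|\le2C_1|w|^2$. This contradicts (\ref{semi}) for small $\eps$. So $y$ lies in a fixed compact set. If (1) failed along a sequence $\eps\to0$, then $D^2h(x)-D^2P_{q_0}(y)$ would be semidefinite for a limit pair with $y\ne x$ and $Jy\neq x$. Its block is traceless, so (\ref{semi}) gives $q_0(y_3)=ix_3$ and $\xi=0$. By (c) and (d), $y=x$ or $Jy=x$, a contradiction.

(2) Now $\eps$ is fixed. For small $\delta$, the blocks of $D^2W^0$ and $D^2W$ are indefinite by (b) and (\ref{wedge}).

We first treat $W^0$ in the slab $|z|\le L+1$. Take $\theta=1/(2C_1^2)$ and two points $(w,z)$, $(w',z')$ with $|w'|\le|w|$ and $w\ne0$. If $|w'|\le\theta|w|$, the difference of the Hessians has $|\tr b|\le2C_1\delta$, $|\xi|\ge|w|/(2C_1)$ and $|c|\le2C_1|w|^2$. It is indefinite by (\ref{semi}). If $|w'|\ge\theta|w|$, we use (\ref{slow}) with $\ell=|w|$, noting that this rescaling changes all Hessians by one congruence. The functions $P_{q_s}$, $\eps\le s\le1$, form a compact family of admissible functions. Hence for small $\delta$ the difference is indefinite, and so are the derivatives of $D^2W^0$ at $(w,z)$. On the axis $w=0$ we apply Lemma \ref{model}(1) to $q_\eps$.

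In the region $|z|\ge L$ we apply the same lemma to $q_1$. The remaining pairs have $|z|\le L$ and $|z'|\ge L+1$. By (b), $|q_s(z)-q_1(z')|$ has a positive lower bound for these values and $s\ge\eps$. So the difference of the blocks is indefinite for small $\delta$. Thus $W^0$ is admissible.

By Lemma \ref{model}(3), $W$ is admissible on $Q_{60}$. It remains to compare $x\in Q_7$ with $y\notin Q_{60}$. If $|y_3|\ge L$, then $W_{11}(y)<0<W_{22}(y)$, because $\operatorname{Re}q_1<0$. If $y\in JQ_{60}$, then $W_{11}(y)=-W_{22}(y)=k\eps$. In both cases (\ref{wedge}) shows that the difference has two diagonal entries of strictly opposite signs. All other $y$ are covered by (1), since $D^2W(x)-D^2h(x)$ and $D^2W(y)-D^2W^0(y)$ are $O(\eps)$.
\end{proof}

Let $U=W^*$, $U^0=(W^0)^*$ and $\Phi=(D_wW,z)$. Both $U$ and $U^0$ are admissible on $\R^3$. Since $W=W^0$ outside $Q_7$, the sets $\Phi(Q_7)$ and $\Phi(Z)$ do not depend on $\mu$, and $U=U^0$ outside $\Phi(Q_7)$. Fix $r$ with $\Phi(Z)\subset\Int Q_r$. We have
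\begin{align}
U=U^0&=P_\gamma,\quad\gamma(z)=-1+iz, &&\text{outside }\Phi(Z), \label{outer}\\
U&=P_{1/(\mu-iz)} &&\text{on }\Phi(Q_1)\supset\{|w|\le\mu,\ |z|\le1\}. \label{inner}
\end{align}
The curve in (\ref{inner}) lies on the circle with center and radius $R=1/(2\mu)$. We claim that on $\Phi(Q_7)$ the block of $D^2U$ belongs to
\[
\mathcal{D}_0=\{b:\|b-[R]\|\le R\}=\{b:\operatorname{diag}(0,-1/\mu)\le b\le\operatorname{diag}(1/\mu,0)\}.
\]
Indeed, if $b_{11}\ge\mu$ and $b_{22}\le-\mu$, then for $\eta\in\R^2$
\begin{equation}
\eta^Tb^{-1}\eta=\frac{\eta_1^2}{b_{11}}-\frac{(b_{12}\eta_1-b_{11}\eta_2)^2}{b_{11}|\det b|}\le\frac{\eta_1^2}{\mu}, \label{inv}
\end{equation}
and likewise $\eta^Tb^{-1}\eta\ge-\eta_2^2/\mu$. Note that $b_{11}\ge0\ge b_{22}$ on $\mathcal{D}_0$.

The next copy of $U$ will be inserted at $x_*=(0,z_*)$, where $z_*=\sqrt3\mu$, on the scale $\mu^2$. The following estimate shows that it can interfere with the present copy only on that scale.

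\begin{lemma}
\label{margin} For every $K>0$ there is $K'$, independent of small $\mu$, with the following property. If $x\in\Phi(Q_7)$ and $m(D^2U(x)-D^2U(x_*))\le K$, then $|x-x_*|\le K'\mu^2$.
\end{lemma}

\begin{proof}
Let $x=\Phi(y)$. For one choice of sign, $D^2U(x)-(D^2U(x_*)\pm KI)$ is semidefinite. We have
\[
\mathcal{L}(D^2U(x_*)\pm KI)=\operatorname{diag}\big([\mu+iz_*]+O(\mu^2),\mp K\big).
\]
By Lemma \ref{leg}, the difference $N$ between $D^2W(y)$ and this matrix is semidefinite. It is bounded independently of $\mu$. We assume $N\ge0$; if $N\le0$, interchange the indices $1$ and $2$ below. Since
\[
0\le N_{22}=-(\eps-\mu)(1+\psi_{22}(y))+O(\mu^2),
\]
(\ref{psi}) gives $N_{22}=O(\mu^2)$ and $|y_2|<3$. From $N_{ij}^2\le N_{ii}N_{jj}$ we get $N_{12},N_{23}=O(\mu)$. Now $W_{12}(y)$ and $W_{23}(y)$ differ from $y_3$ and $y_1$ by at most $k\eps<1/2$. Hence $|y_1|,|y_3|<1$.

Near such a point $\psi=y_1^2/2-g(y_2)$. Therefore
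\[
N_{11}=O(\mu^2),\qquad N_{12}=y_3-z_*+O(\mu^2),\qquad N_{13}=y_2,\qquad N_{23}=y_1.
\]
Using $N_{ij}^2\le N_{ii}N_{jj}$ again, we find $y_1,y_2=O(\mu)$ and $y_3-z_*=O(\mu^2)$. Finally $D_wW(y)=[\mu+iy_3](y_1,y_2)^T=O(\mu^2)$.
\end{proof}

We can now close the cycle.

\begin{proof}[Proof of Theorem \ref{point}]
Let $\omega=e^{2\pi i/3}$, $\kappa=4\mu^2$, and
\[
\tau(q)=R+\omega(q+1+R),\qquad S(w,z)=(\kappa\bar\omega w,\ z_*+\kappa z).
\]
The map $\tau$ is a rotation of $\C$ of order three; call its center $o$. The points $R$, $\tau(R)$ and $\tau^2(R)=-1-R$ are at mutual distance $2R+1$. So any two blocks taken from two different sets
\[
\mathcal{D}_j=\{b:\|b-[\tau^j(R)]\|\le R\},\qquad j=0,1,2,
\]
have indefinite difference. The map $S^3$ is the dilation by $\kappa^3$ about the fixed point $x_\infty$ of $S$. Define
\[
\mathcal{R}f=P_o+\kappa^{-2}(f-P_o)\circ S.
\]
By (\ref{inner}), in the ball $|x|\le1/(4\mu)$ we have
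\[
\mathcal{R}U=P_{\gamma_\mu},\qquad\gamma_\mu(z)=\tau^{-1}\Big(\frac1{\mu-i(z_*+\kappa z)}\Big).
\]
Since $\mu-iz_*=2\mu e^{-i\pi/3}$, we find $\gamma_\mu(0)=-1$ and $\gamma_\mu'(0)=i$, while $\gamma_\mu^{(j)}=O(\mu^{j-1})$ for $j\ge2$. Thus
\begin{equation}
\gamma_\mu\to\gamma\quad\text{in }C^\infty_{loc}(\R)\text{ as }\mu\to0. \label{conv}
\end{equation}

Let $B=\{|x|\le20r\}$, and fix $\zeta\in C_c^\infty(\Int B)$ equal to $1$ near $Q_{7r}$. Put
\[
V=\zeta U+(1-\zeta)\mathcal{R}U,\qquad\Omega=B\setminus SB.
\]
For small $\mu$ we have $SB\subset\Int\Phi(Q_1)$, so $\mathcal{R}V=\mathcal{R}U=V$ near $\partial B$. Hence there is a smooth function $v$ on $\R^3\setminus\{x_\infty\}$ with $v=V$ on $\Omega$ and $\mathcal{R}v=v$. It satisfies
\[
D^2v(Sx)=\Theta(D^2v(x)),\qquad\Theta(M)=D^2P_o+O_S(M-D^2P_o)O_S^T,
\]
where $O_S=\kappa^{-1}DS$ is orthogonal. The isometry $\Theta$ has order three and preserves the indefiniteness of differences. It sends $\operatorname{diag}([q],0)$ to $\operatorname{diag}([\tau(q)],0)$, and on blocks it permutes the $\mathcal{D}_j$ cyclically. In particular, $D^2v$ is defined on the compact manifold
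\[
X=(\R^3\setminus\{x_\infty\})/\langle S^3\rangle=\Omega\cup S\Omega\cup S^2\Omega.
\]

\textbf{Claim.} For small $\mu$, the map $D^2v$ is spacelike on $X$.

Split $\Omega$ into $A=\Phi(Q_7)\setminus SB$ and $T=B\setminus\Phi(Q_7)$. On any fixed ball, and outside $\Phi(Q_7)$, $V$ agrees with $\zeta U^0+(1-\zeta)P_{\gamma_\mu}$. This function tends to $U^0$ in $C^3_{loc}$, by (\ref{outer}) and (\ref{conv}). Hence $\|D^2v\|\le K$ on $T$, with $K$ independent of $\mu$. Also, for every fixed ball $B'$ and small $\mu$,
\begin{equation}
V\text{ is admissible on }B'\setminus\Phi(Q_7). \label{Vadm}
\end{equation}
On $Q_r\supset A$, the function $V=U$ is admissible. On $B\setminus\Int\Phi(Z)$ its block is $[\gamma(z)]+o(1)$, so
\begin{equation}
V_{11}<0<V_{22}\quad\text{on }B\setminus\Int\Phi(Z), \label{left}
\end{equation}
whereas $V_{11}\ge0\ge V_{22}$ on $A$. Together these facts show that $v$ is admissible on $\Omega$.

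By the cyclic symmetry, it remains to compare $x\in\Omega$ with $Sy$, where $y\in\Omega$. There are four cases.

If $x,y\in A$, the two blocks lie in $\mathcal{D}_0$ and $\mathcal{D}_1$.

If $x,y\in T$, the difference of the blocks is within $2K$ of $[\tau(0)]$. It is indefinite, since $|\tau(0)|\ge R/2$.

If $x\in T$ and $y\in A$, the difference of the blocks is within $R+K$ of $[\tau(R)]$. It is indefinite, since $|\tau(R)|\ge\sqrt3R$.

Finally let $x\in A$ and $y\in T$, and suppose that $D^2v(x)-D^2v(Sy)$ is semidefinite. Since $D^2U(x_*)=\Theta(\operatorname{diag}([-1],0))$, we have $\|D^2v(Sy)-D^2U(x_*)\|\le K+1$. By Lemma \ref{margin}, $x=Sx'$ with $x'$ in a ball $B'\supset B$ independent of $\mu$. Here $x'\notin B$, and $v=\mathcal{R}U=V$ near $x'$. So $D^2V(x')-D^2V(y)$ is semidefinite, which contradicts (\ref{Vadm}). The Claim is proved.

Let $u(x)=(v-P_o)(x_\infty+x)$ and $u(0)=0$. Then (\ref{DH}) holds with $\rho=\kappa^3$, and $Du$ is globally Lipschitz. By the Claim and Lemma \ref{ext}, $u$ solves an equation (\ref{FN}) of the required kind away from $0$. A $C^{1,1}$ function which solves (\ref{FN}) almost everywhere is a viscosity solution \cite{Li}. If $u$ had a second order expansion at $0$, then by (\ref{DH}) it would be a quadratic form, contrary to the Claim.
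\end{proof}

\section{\textbf{Proof of the Main Theorem}}

We keep the objects of Section 3, taking $\delta$ and then $\mu$ smaller where needed. We would like to insert a second copy of the singularity along the strand in $JQ_{60}$. For smooth $F$, unique continuation stands in the way of an exact copy. So we first include $v$ in a one parameter family whose parameter is divided by three at each step.

For small $t$ let
\[
W_t=W+tP_{-iq'_{s(w)}},\qquad U_t=W_t^*,\qquad\Phi_t=(D_wW_t,z).
\]
Lemma \ref{leg} applies to $W_t$ in the slab $|z|<21r$. On $Q_{60}$ we have
\begin{equation}
W_t=h+(\eps+t)P_1-(\eps-\mu)\psi,\qquad W_t\circ J=h+(k\eps-t)P_1. \label{tsheets}
\end{equation}
In a neighborhood of $B$ set
\[
V_t=\zeta\Big(U_t-t\Big(\frac3\kappa-1\Big)(P_1-\psi^r)\Big)+(1-\zeta)\mathcal{R}U_{3t}.
\]
Then $V_0=V$, $V_t=U_t$ on $Q_r$, and $\mathcal{R}V_{3t}=V_t$ near $\partial B$. Hence the formulas
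\[
H(x,t)=D^2V_t(x)\quad(x\in\Omega),\qquad H(Sx,3t)=\Theta(H(x,t))
\]
define a smooth map near $X\times\{0\}$ in the four dimensional manifold obtained from $(\R^3\setminus\{x_\infty\})\times\R$ by identifying $(x,t)$ with $(S^3x,27t)$.

\begin{lemma}
\label{family} The map $H$ is spacelike on a neighborhood of $X\times\{0\}$.
\end{lemma}

\begin{proof}
By the Claim and compactness, it suffices to show that the derivative of $H$ at $(x,0)$, $x\in\Omega$, is indefinite in every direction $(e,\dot t)\ne0$.

For $x\in Q_r$, Lemma \ref{leg} reduces this to the same statement for $D^2W_t$. On $Q_7$ it follows from Lemma \ref{model}(3). Outside $Q_7$ we use Lemma \ref{model}(2). It applies directly near the axis and for $|z|>L$. Elsewhere, after the rescaling in (\ref{slow}), $W_t$ and $\partial_tW_t$ at $t=0$ are within $O(\delta)$ in $C^3$ of $P_{q_s}$ and $P_{-iq_s'}$ for some $s$. So the conclusion persists for small $\delta$.

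Under the inversion $q\mapsto\tilde q=1/\bar q$, the variation $-iq'$ becomes $i\tilde q'$. Hence, at $t=0$, we have $\partial_tU_t=P_{i\gamma'}=-P_1$ on $B\setminus Q_r$, and $\partial_t\mathcal{R}U_t=\kappa^{-1}P_{i\gamma_\mu'}$ on $B$.

On $Q_{7r}\setminus Q_r$ we have $V=P_\gamma$, so $\partial_eH$ has zero diagonal. Also
\[
\partial_tV_t=-P_1-(3/\kappa-1)(P_1-\psi^r).
\]
By (\ref{psi}), the first two diagonal entries of $\partial_tH$ are at most $-1$ and at least $1$, respectively. This settles the case $\dot t\ne0$, and the case $\dot t=0$ is in the Claim.

On $B\setminus Q_{7r}$, (\ref{conv}) gives $V\to P_\gamma$ and $\frac\kappa3\partial_tV_t\to-P_1$ in $C^3$ as $\mu\to0$. So the assertion follows for small $\mu$ from Lemma \ref{model}(2) with $q=\gamma$.
\end{proof}

Thus $H$ embeds a smaller neighborhood of $X\times\{0\}$ as a four dimensional manifold $\mathcal{Y}$ of matrices, whose chords and nonzero tangent vectors are indefinite. We may take $\mathcal{Y}$ invariant under $\Theta$.

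Now we bring the second strand very close to the first. Let $a>0$ be small in terms of all previous choices. For $0\le t\le a/3$ define, on $Q_{60}$,
\[
G_t=h+(k\eps-t)P_1-\big((k-1)\eps-a\big)\psi^8-(\eps-\mu)\psi,
\]
where $\psi^8(x)=64\psi(x/8)$ as before. By (\ref{tsheets}) and (\ref{psi}),
\begin{gather}
G_t=W_t\circ J\ \text{ near }Q_{60}\setminus\Int Q_{56},\qquad G_t=W_{a-t}\ \text{ on }Q_8, \label{graft}\\
(G_t)_{11}\ge\eps+\tfrac23a,\qquad(G_t)_{22}\le-\eps-\tfrac23a\qquad\text{outside }\Int Q_7. \label{gap}
\end{gather}
Let $\tilde W_t=G_t\circ J$ on $JQ_{60}$, and $\tilde W_t=W_t$ elsewhere. Its Hessian lies in $\mathcal{O}$, so it has a partial Legendre transform $\tilde U_t$. This agrees with $U_t$ outside $\Phi_t(JQ_{56})\subset Q_r$. Since the transform commutes with $J$, we also have
\begin{equation}
\tilde U_t\circ J=U_{a-t}\quad\text{on }\Phi_{a-t}(Q_8). \label{copy}
\end{equation}
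The balls $SB$ and $JSB$ are disjoint, because they lie in the images of $Q_1$ and $JQ_1$ under the diffeomorphism $(D_w\tilde W_t,z)$. Put
\begin{gather*}
\tilde V_t=V_t+\tilde U_t-U_t,\qquad\Omega'=B\setminus\Int(SB\cup JSB),\\
\Gamma=\{\Theta^j(D^2\tilde V_t(x)):x\in\Omega',\ 0\le t\le a/3,\ j=0,1,2\}.
\end{gather*}

\begin{lemma}
\label{gamma} For small $a$, the set $\Gamma$ satisfies the hypotheses of Lemma \ref{ext}.
\end{lemma}

\begin{proof}
Up to the action of $\Theta$, the set $\Gamma$ is the union of three compact sets, consisting of the matrices

(i) $H(x,t)$, with $x\in\overline\Omega\setminus\Phi_t(\Int JQ_{56})$ and $0\le t\le a/3$;

(ii) $H(x,t)$, with $x\in\overline\Omega\cap\Phi_t(Q_7)$ and $2a/3\le t\le a$;

(iii) $\mathcal{L}(D^2G_t(x))$, with $x\in Q_{56}\setminus\Int Q_7$ and $0\le t\le a/3$.

\noindent The sets (i) and (ii) lie in $\mathcal{Y}$. The map in (iii) is a spacelike embedding, by Lemmas \ref{model}(3) and \ref{leg}. By (\ref{gap}), and by (\ref{inv}) with $\eps$ in place of $\mu$, its blocks lie in the compact set $\mathcal{D}'=\{b\in\mathcal{D}_0:\|b\|\le1/\eps\}$. Since $|\tau(0)|=|\tau^2(0)|\ge R/2$, a matrix in (iii) has indefinite difference with every matrix in the image of (iii) under $\Theta$ or $\Theta^2$.

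It remains to compare (iii) with the images of (i) and (ii) under the powers of $\Theta$. Let $X_1=\Int\Phi(Z)\setminus SB$, an open subset of $X$. A block in $\mathcal{D}'$ has indefinite difference with the block of $D^2v$ at any point of $X\setminus X_1$. On $B\setminus\Int\Phi(Z)$ this follows from (\ref{left}). On $S^jA$, $j=1,2$, the latter block lies in $\mathcal{D}_j$, and on $S^jT$ it is within $K$ of $[\tau^j(0)]$. By compactness, the same is true of $H(\cdot,t)$ for small $t$. So we need only consider those matrices in (i) and (ii) whose base point is in $X_1$.

Such a matrix has the form $\mathcal{L}(D^2W_{t'}(y))$, with $y$ within distance $1$ of $Z$. Suppose that its difference with a matrix $\mathcal{L}(D^2G_t(x))$ from (iii) is semidefinite. Then $D^2G_t(x)-D^2W_{t'}(y)$ is semidefinite. It differs from $D^2h(x)-D^2W^0(y)$ by $O(\eps)$, so Lemma \ref{adm}(1) leaves the following possibilities.

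If $|Jy-x|<1$, we are in (i), and $Jy\in Q_{60}\setminus\Int Q_{56}$. By (\ref{graft}), $D^2W_{t'}(y)=D^2G_{t'}(Jy)$. Lemma \ref{model}(3) gives $(x,t)=(Jy,t')$. The two matrices are equal, and $x\in\partial Q_{56}$.

If $|y-x|<1$ and $y\notin Q_7$, we are again in (i), so $t'\le a/3$. The first two diagonal entries of $D^2W_{t'}(y)$ are $\eps+t'$ and $-\eps-t'$. By (\ref{gap}) the difference is indefinite, so this case does not occur.

If $|y-x|<1$ and $y\in Q_7$, then $x\in\Int Q_8$, where $G_t=W_{a-t}$. By Lemma \ref{model}(3) the two matrices are equal.

Therefore distinct elements of $\Gamma$ have indefinite difference. Moreover, (iii) meets the other pieces of $\Gamma$ only at parameters $(x,t)$ with $x\in\partial Q_{56}\cup\Int Q_8$. By (\ref{graft}), the matrices of (iii) with nearby parameters lie in $\mathcal{Y}$. So near each of its points, $\Gamma$ is contained in $\mathcal{Y}$, or in the manifold parametrized in (iii), or in an image of the latter under a power of $\Theta$.
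\end{proof}

It remains to assemble the solution.

\begin{proof}[Proof of Theorem \ref{main}]
Lemmas \ref{gamma} and \ref{ext} give an operator $F$ vanishing on $\Gamma-D^2P_o$. This set is invariant under conjugation by $O_S$. Let
\[
S_0=S,\qquad S_1=JS,\qquad\sigma_0(t)=t/3,\qquad\sigma_1(t)=(a-t)/3.
\]
Both $\sigma_j$ map $[0,a/3]$ into itself. Put $u^0_t=\tilde V_t-P_o$. Recall that $V_t=\mathcal{R}U_{3t}$ near $\partial B$, and note that $P_o\circ J=P_o$. Together with (\ref{copy}), this gives
\[
u_t^0\circ S_j=\kappa^2u^0_{\sigma_j(t)}\quad\text{near }\partial B,\qquad j=0,1.
\]
So we may define smooth functions $u_t^n$ on $B$ by
\[
u_t^{n+1}=u_t^0\ \text{ on }\Omega',\qquad u_t^{n+1}\circ S_j=\kappa^2u^n_{\sigma_j(t)}\ \text{ on }B.
\]
Their Hessians are bounded uniformly in $n$ and $t$.

Let $\Sigma_0$ be the Cantor set generated by $S_0$ and $S_1$. These similarities have ratio $\kappa$ and map $B$ to disjoint subsets of $B$. Hence $\Sigma_0$, which lies on the $x_3$-axis, has Hausdorff dimension $\log2/\log(1/\kappa)>0$. Near each point outside $\Sigma_0$, the sequence $u_0^n$ is eventually constant. It therefore converges to a function $u\in C^{1,1}(B)$ which is smooth outside $\Sigma_0$. The linear parts of the $S_j$ are $\pm\kappa O_S$, so $D^2u\in\Gamma-D^2P_o$ outside $\Sigma_0$. Thus $u$ solves (\ref{FN}) almost everywhere, and hence in the viscosity sense \cite{Li}.

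Let $x\in\Sigma_0$. For every $n$, the point $x$ lies in a ball $S_{j_1}\cdots S_{j_n}B$, and
\[
\kappa^{-2n}u\circ S_{j_1}\cdots S_{j_n}=u^0_{t_n}\quad\text{on }\Omega'
\]
for some $t_n\in[0,a/3]$. If $u$ had a second order expansion at $x$, the uniform distance on $\Omega'$ from $u^0_{t_n}$ to the quadratic polynomials would tend to zero. Then some $u_t^0$ would be quadratic on $\Omega'$, which contradicts Lemma \ref{family}.

Finally, $\sigma_0(0)=0$ gives $u\circ S=\kappa^2u$ on $B$. This identity extends $u$ to a solution in $\R^3$ with bounded Hessian and closed singular set $\Sigma=\bigcup_{n\ge0}S^{-n}\Sigma_0$. After moving $x_\infty$ to the origin, (\ref{DH}) holds with $\rho=\kappa^3$.
\end{proof}

\section{\textbf{Smooth Entire Solutions}}

We derive Theorem \ref{entire} from Theorem \ref{point} by following a continuity path until it breaks down.

\begin{proof}[Proof of Theorem \ref{entire}]
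Take $F$ and $u$ from Theorem \ref{point}, and write $F=\tr+G$ with $G$ smooth and compactly supported. Let $\phi\in C_c^\infty(B_1)$ satisfy $0\le\phi\le1$ and $\phi=1$ near $0$. The function $f=\Delta u+\phi G(D^2u)$ vanishes near $0$, so it is smooth. For $0\le t\le1$ consider the uniformly elliptic problem
\[
\Delta v+t\phi\,G(D^2v)=f\ \text{ in }B_2,\qquad v=u\ \text{ on }\partial B_2.
\]
The set of $t$ for which there is a solution in $C^\infty(\overline{B}_2)$ contains $0$. It is relatively open, by the implicit function theorem and Schauder theory. It does not contain $1$, since by the Alexandrov maximum principle \cite[Theorem 9.1]{GT} such a solution would equal $u$. So this set is not closed, and there are smooth solutions $v_j$, with parameters $t_j$, such that $\|v_j\|_{C^3(\overline B_2)}\to\infty$.

The Laplacians $\Delta v_j$ are uniformly bounded, and they equal $f$ outside the support of $\phi$. Hence the $v_j$ are bounded in $C^1(\overline B_2)$ and in $C^3(\overline B_2\setminus B_1)$. We also have $\Delta v_j=f$ in the open set where $D^2v_j\notin\operatorname{supp}G$. In this set, $\pm\partial_{ee}v_j+C|x|^2$ is strictly subharmonic for all unit vectors $e$, with $C$ depending only on $f$. So its maximum is attained on $\partial B_2$ or at a point where $D^2v_j\in\operatorname{supp}G$. Thus the $D^2v_j$ are uniformly bounded.

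It follows that $N_j=\max|D^3v_j|\to\infty$, and that for large $j$ the maximum is attained at a point $y_j\in B_1$. Set
\[
\tilde v_j(x)=N_j^2\big(v_j(y_j+x/N_j)-v_j(y_j)-Dv_j(y_j)\cdot x/N_j\big).
\]
In $B_{N_j}$ we have $\|D^2\tilde v_j\|\le C$ and $|D^3\tilde v_j|\le|D^3\tilde v_j(0)|=1$. The Schauder estimates for the differentiated equation bound $\tilde v_j$ locally in $C^{3,1/2}$. So a subsequence converges in $C^3_{loc}(\R^3)$ to a solution of
\[
(1-\theta)\Delta\tilde v+\theta F(D^2\tilde v)-c=0,
\]
where $\theta\in[0,1]$ and $c$ are constants. This equation is smooth and uniformly elliptic, so $\tilde v$ is smooth. Its Hessian is bounded, and $|D^3\tilde v(0)|=1$.
\end{proof}

\end{document}
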